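\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Norm}{Norm}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Perfect powers without modularity]{Perfect powers in elliptic divisibility sequences without modularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(B_n)_{n\ge 1}$ be the elliptic divisibility sequence of a non-integral point $P$ of infinite order on an elliptic curve $E/\Q$. Nowroozi and Siksek showed that only finitely many $B_n$ are perfect powers, provided that $E$ has positive discriminant and $P$ lies on the identity component of $E(\R)$. They bound the exponent by means of modularity and level lowering over totally real fields.

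We bound the exponent by a counting argument whose main tool is the Mordell--Weil theorem. The argument needs neither the hypothesis on the discriminant nor the one on the component.
\end{abstract}

\maketitle

\section{Introduction}

A rapidly growing sequence of arithmetic origin is expected to contain few perfect powers. For non-degenerate binary recurrences, finiteness is due to Peth\H{o} \cite{Petho} and to Shorey and Stewart \cite{ShoreyStewart}. Here we treat the elliptic analogue.

Fix an elliptic curve $E/\Q$, a Weierstrass equation for it with integer coefficients and discriminant $\Delta$, and a point $P\in E(\Q)$ of infinite order. The \emph{elliptic divisibility sequence} $(B_n)_{n\ge1}$ of $P$ is defined by
\[
x(nP)=A_n/B_n^2,\qquad A_n,B_n\in\Z,\quad B_n\ge 1,\quad \gcd(A_n,B_n)=1.
\]
Everest, Reynolds and Stevens asked whether the perfect powers in such a sequence are finite in number. From Faltings' theorem they deduced that this is so for each exponent separately \cite[Theorem 1.1]{ERS}.

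\begin{theorem}[Everest, Reynolds and Stevens]\label{thm:ERS}
Given $\ell\ge2$, the set of $n$ such that $B_n$ is an $\ell$-th power is finite.
\end{theorem}

What remains is to bound the exponent. Reynolds \cite{Reynolds} did this when $B_1$ is divisible by $2$ or $3$, and also when $B_1>1$ and $E$ has the form $y^2=x^3+d$. Alfaraj \cite{Alfaraj} dealt with $B_1>1$ on the curves $y^2=x(x^2+b)$, $b>0$. The most general result we know of is \cite[Theorem 3]{NS}.

\begin{theorem}[Nowroozi and Siksek]\label{thm:NS}
If $B_1>1$, $\Delta>0$, and $P$ lies on the identity component of $E(\R)$, then $B_n$ is a perfect power for only finitely many $n$.
\end{theorem}

All three papers use Frey curves. The one in \cite{NS} lives over a totally real field, and the proof calls on modularity over such fields, level lowering, an irreducibility criterion resting on Merel's theorem, and bounds for Hecke eigenvalues of Hilbert modular forms. We give a proof of Theorem~\ref{thm:NS} that uses none of these, and that needs only the first hypothesis.

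\begin{theorem}\label{thm:main}
If $B_1>1$, then there is a constant $\ell_0$ such that no $B_n$ is an $\ell$-th power for a prime $\ell>\ell_0$. Consequently $B_n$ is a perfect power for only finitely many $n$.
\end{theorem}

\noindent\textbf{Remark.} In \cite[Theorem 4]{NS} this stronger statement is derived from three conjectures over number fields: Serre's modularity and uniformity conjectures, and the Ramanujan--Petersson conjecture.

\medskip

The idea is that one solution produces too many others. If $B_n$ is an $\ell$-th power and $\ell$ is large, then $n$ has a great many divisors. These give more than any fixed power of $\ell$ rational points on a cyclic cover of $E$ of degree $\ell$. By descent, the Jacobian of the cover has rank at most a fixed power of $\ell$. But points that come from divisors of nearly the same size are linearly independent, and the pigeonhole principle gives a contradiction.

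Several ingredients have earlier sources. That a large exponent forces $n$ to be highly divisible is the starting point of \cite{Reynolds}, \cite{Alfaraj} and \cite{NS}. Reynolds \cite[Sections 4 and 5]{Reynolds} also passes from $n$ to a divisor of $n$, uses division polynomials, and iterates the divisibility in an example. The descent is of the kind Faddeev \cite{Faddeev} used for Fermat curves. The independence is a form of Mumford's gap principle \cite{Mumford}, which we prove directly because we need it uniformly in $\ell$. That the count should be polynomial in $\ell$ was suggested by the explicit Mordell bound of Yu, Yuan and Zhou \cite{YYZ}, although we do not use their result. For fixed $\ell$, Bhakta \cite{Bhakta} counts powers among denominators by combining rank bounds with the uniform Mordell theorem.

Section~\ref{sec:background} collects elementary facts about $(B_n)$, and Section~\ref{sec:prelim} proves two classical estimates. In Section~\ref{sec:key} we state the counting result, Proposition~\ref{prop:key}, and deduce Theorem~\ref{thm:main}. Section~\ref{sec:proof} contains the proof of the proposition.

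\section{Background}\label{sec:background}

Unless stated otherwise, implied constants depend only on the equation of $E$, on $P$, and on auxiliary choices made once and for all. They never depend on $\ell$ or on an index of the sequence. We write $h$ for the logarithmic height on $\Q$. If $g\in\Q(E)$ is even and non-constant, then \cite[Theorem VIII.9.3]{AEC}
\begin{equation}\label{eqn:height}
h(g(mP))=\deg(g)\,\hat h(P)\,m^2+O_g(1),\qquad \hat h(P)>0.
\end{equation}
The following properties are well known.

\begin{proposition}\label{prop:val}
Let $p$ be a prime, and let $k,m\ge1$.
\begin{enumerate}[(i)]
\item $B_m\mid B_{km}$. If $p\mid B_m$ and $p\nmid k$, then $v_p(B_{km})=v_p(B_m)$.
\item If $p\mid B_m$, then $v_p(B_{pm})\ge v_p(B_m)+1$, with equality if $p^2\mid B_m$.
\item There is a constant $\delta_p$ such that $v_p(B_n)\le v_p(n)+\delta_p$ for all $n$.
\end{enumerate}
\end{proposition}

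\begin{proof}
The non-integral points of $E(\Q_p)$, together with $O$, form a subgroup, which $t=-x/y$ identifies with the formal group on $p\Z_p$. This is \cite[Proposition VII.2.2]{AEC}, whose proof applies to any integral equation. If $p\mid B_m$ then $v_p(t(mP))=v_p(B_m)$. Since $[k](t)\in kt+t^2\Z[[t]]$, we obtain (i) and (ii). The indices $n$ with $p\mid B_n$, if there are any, are the multiples of some $r$. For these, $v_p(B_{rk})\le v_p(B_{prk})=v_p(B_{pr})+v_p(k)$, which gives (iii).
\end{proof}

From now on we suppose $B_1>1$, fix a prime $q\mid B_1$, and define positive integers
\[
D_m=\frac{B_{qm}}{qB_m}.
\]
The next lemma is the source of our many solutions.

\begin{lemma}\label{lem:power}
Suppose $B_n$ is an $\ell$-th power. If $q\mid m$ and $qm\mid n$, and every prime factor of $n/m$ divides $B_m$, then $D_m$ is an $\ell$-th power.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:val} we have $q^2\mid B_q\mid B_m$, and therefore $q\nmid D_m$. Let $p$ be a prime factor of $D_m$. Part (i) shows that $p\nmid B_m$. Hence $p\nmid n/m$, and part (i) again gives $v_p(D_m)=v_p(B_{qm})=v_p(B_n)$.
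\end{proof}

We now relate the $D_m$ to the values of a fixed function on $E$. Let $\psi$ be the $q$-th division polynomial. It has simple zeros at the non-zero points of $E[q]$ and a pole of order $q^2-1$ at $O$. Moreover $x\circ[q]=\theta/\psi^2$, where $\theta,\psi^2\in\Z[x]$ are coprime of degrees $q^2$ and $q^2-1$ \cite[Exercise 3.7]{AEC}. Put
\[
f=\frac{\psi\circ[q]}{\psi},\qquad Z=E[q^2]\setminus\{O\}.
\]
The function $f$ is even and its divisor has support $Z$. It has simple zeros on $E[q^2]\setminus E[q]$ and poles of order $q^2$ on $E[q]\setminus\{O\}$.

To keep away from $Z$ at the real place, choose an open neighbourhood $V$ of $O$ in $E(\R)$ whose closure misses $Z$, and put
\[
\Omega=\overline V\cup\{Q\in E(\R): q^2Q\notin V\}.
\]
Then $\Omega$ is compact and disjoint from $Z$, and
\begin{equation}\label{eqn:Omega}
\text{for every $Q\in E(\R)$, at least one of $Q$ and $q^2Q$ lies in $\Omega$.}
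\end{equation}

\begin{lemma}\label{lem:f}
Let $\gamma=\deg(f)\,\hat h(P)$.
\begin{enumerate}[(i)]
\item $f(mP)=\kappa_mD_{qm}/D_m^{q^2}$, where the $\kappa_m$ lie in a finite subset of $\Q^\times$.
\item If $mP\in\Omega$, then $\log D_{qm}\ge\gamma m^2-O(1)$.
\item The number of distinct prime factors of $B_{q^j}$ tends to infinity with $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
The number $x(qmP)$ is the quotient of the integers $B_m^{2q^2}\theta(mP)$ and $B_m^{2q^2}\psi(mP)^2$. These are the values of two fixed coprime binary forms at the coprime pair $(A_m,B_m^2)$, so their greatest common divisor divides the resultant of the forms. That greatest common divisor is $g_m^2$, where $g_m=B_m^{q^2}\psi(mP)/B_{qm}$. Thus $g_m$ takes finitely many values, and (i) holds with $\kappa_m=q^{1-q^2}g_{qm}/g_m$.

On $\Omega$ the function $|f|$ is bounded away from zero. So if $mP\in\Omega$ then $D_m^{q^2}\ll D_{qm}$, whence $h(f(mP))\le\log D_{qm}+O(1)$. Now \eqref{eqn:height} gives (ii).

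By \eqref{eqn:Omega} and (ii), we have $\log B_{q^{j+2}}\ge\gamma q^{2j}-O(1)$ for infinitely many $j$. A fixed prime $p$ contributes only $O_p(j)$ to this logarithm, by Proposition~\ref{prop:val}(iii). As $B_{q^j}\mid B_{q^{j+1}}$, part (iii) follows.
\end{proof}

\section{Preliminaries from Descent and Function Theory}\label{sec:prelim}

Our first estimate is the usual descent bound, with the dependence on $\ell$ recorded. It relies on the following textbook facts.
\begin{itemize}
\item If $A$ is an abelian variety over a number field $M$, then $A(M)$ is finitely generated. If $\ell R\in A(M)$, then $M(R)/M$ is unramified at the primes of good reduction not dividing $\ell$. See \cite[Part C]{HS}.
\item If $M$ has degree $d$ and is unramified outside a finite set $S$ of rational primes, then its discriminant and class number satisfy
\begin{equation}\label{eqn:disc}
|\Delta_M|\le\prod_{p\in S}(pd)^d,\qquad h_M\le 2^d|\Delta_M|.
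\end{equation}
The first inequality follows from the bound $e-1+v_{\mathfrak p}(e)$ for the exponent of the different at a prime $\mathfrak p$ of ramification index $e$ \cite[Theorem III.2.6]{Neukirch}. For the second, each class contains an ideal of norm at most $|\Delta_M|^{1/2}$ by Minkowski's theorem, and $\sum_{\mathfrak a}\Norm(\mathfrak a)^{-2}\le(\pi^2/6)^d$.
\end{itemize}

\begin{lemma}\label{lem:descent}
Fix $s\ge1$ and a finite set of primes $T$. Let $\ell$ be an odd prime, and let $A/\Q$ be an abelian variety of dimension $s(\ell-1)/2$ with good reduction outside $S=T\cup\{\ell\}$. Suppose $A$ has an endomorphism $\sigma$ over $\Q(\mu_\ell)$ with $1+\sigma+\dots+\sigma^{\ell-1}=0$. Then $\rank A(\Q)\le\ell^{O(1)}$, where the constant depends only on $s$ and $T$.
\end{lemma}

\begin{proof}
Let $\lambda=1-\sigma$. As $\lambda^{\ell-1}$ is $\ell$ times a unit of $\Z[\sigma]$, the map $\lambda$ is an isogeny with kernel $A[\lambda]\cong\F_\ell^s$. The field $M=\Q(\mu_\ell,A[\lambda])$ has degree $d\le\ell^{1+s^2}$ and is unramified outside $S$.

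Let $G$ be the Galois group of the maximal extension of $M$ unramified outside $S$. The Kummer map embeds $A(M)/\lambda A(M)$ in $\Hom(G,\F_\ell)^s$. In turn, $\Hom(G,\F_\ell)$ embeds in the group of classes in $M^\times/M^{\times\ell}$ whose valuations outside $S$ are divisible by $\ell$. This last group is an extension of $\Cl(\OO_{M,S})[\ell]$ by $\OO_{M,S}^\times/\OO_{M,S}^{\times\ell}$. By the $S$-unit theorem its dimension is at most $d(\#S+1)+\log_2h_M$, which is at most $\ell^{O(1)}$ by \eqref{eqn:disc}. Finally,
\[
\rank A(\Q)\le\dim_{\F_\ell}A(M)/\ell A(M)\le(\ell-1)\dim_{\F_\ell}A(M)/\lambda A(M).\qedhere
\]
\end{proof}

The second estimate is a weak form of a theorem of Cartwright \cite{Cartwright}. We derive it from Bloch's theorem \cite[Section XII.1]{Conway}: if $H$ is holomorphic on a neighbourhood of the closed disc with centre $\tau$ and radius $r$, then the image of $H$ contains a disc of radius $r|H'(\tau)|/72$. For an open disc $U$, let $\frac12U$ denote the concentric open disc of half the radius.

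\begin{lemma}\label{lem:Bloch}
Let $F$ be holomorphic and nowhere zero on an open disc $U\subset\C$, and suppose that $F$ takes no value at more than $\nu$ points. Then $\log|F(\tau_1)/F(\tau_2)|\le144\pi\nu$ for all $\tau_1,\tau_2\in\frac12U$.
\end{lemma}

\begin{proof}
Write $F=\exp H$, and let $2r$ be the radius of $U$. A disc of radius greater than $\pi\nu$ contains $\nu+1$ points that are congruent modulo $2\pi i$, so it cannot lie in $H(U)$. Hence $|H'|\le72\pi\nu/r$ on $\frac12U$. Integrate from $\tau_2$ to $\tau_1$.
\end{proof}

\section{A Key Proposition and the Proof of Theorem~\ref{thm:main}}\label{sec:key}

Call a positive integer $m$ \emph{$\ell$-admissible} if $mP\in\Omega$ and both $D_m$ and $D_{qm}$ are $\ell$-th powers.

\begin{proposition}\label{prop:key}
There is a positive integer $\alpha$ such that, for all sufficiently large primes $\ell$, every interval $[X,2X]$ with $X>0$ contains at most $\ell^\alpha$ integers that are $\ell$-admissible.
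\end{proposition}

We postpone the proof to the next section and first deduce the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $k=\alpha+2$. By Lemma~\ref{lem:f}(iii), we may fix $j\ge1$ and distinct primes $p_1,\dots,p_k$, different from $q$, that divide $B_{q^j}$.

Suppose $B_n$ is an $\ell$-th power, where the prime $\ell$ is large in terms of these choices. Since $q\mid B_n$ we have $v_q(B_n)\ge\ell$, and Proposition~\ref{prop:val}(iii) gives $v_q(n)\ge\ell-\delta_q\ge j+4$. Hence each $p_i$ divides $B_n$, and in the same way $v_{p_i}(n)\ge\ell-\delta_{p_i}\ge\ell/2$.

Let $e=p_1^{e_1}\cdots p_k^{e_k}$ with $0\le e_i\le\ell/2$. By \eqref{eqn:Omega} we can choose
\[
m\in\left\{\frac{n}{q^4e},\ \frac{n}{q^2e}\right\}\qquad\text{with}\qquad mP\in\Omega.
\]
Then $q^j\mid m$ and $q^2m\mid n$. The prime factors of $n/m$ are among $q,p_1,\dots,p_k$, so they all divide $B_m$. Lemma~\ref{lem:power}, applied to $m$ and to $qm$, shows that $m$ is $\ell$-admissible.

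Different $e$ give different $m$, so we have found at least $(\ell/2)^k$ such integers. They lie between $nq^{-4}(p_1\cdots p_k)^{-\ell/2}$ and $n$, a range covered by $O(\ell)$ intervals $[X,2X]$. Proposition~\ref{prop:key} now gives
\[
(\ell/2)^{\alpha+2}\ll\ell^{\alpha+1},
\]
and so $\ell$ is bounded. Every perfect power is a power with prime exponent, so the last assertion follows from Theorem~\ref{thm:ERS}.
\end{proof}

\section{Proof of Proposition~\ref{prop:key}}\label{sec:proof}

Let $\cE$ be the minimal proper regular model of $E$ over $\Z$. We write $\overline Q$ for the closure of a rational point $Q$ in a model. For distinct $Q,Q'\in E(\Q)$, let $b(Q,Q')$ be the positive integer whose valuation at each prime $p$ is the intersection number of $\overline Q$ and $\overline{Q'}$ above $p$. Sections of $\cE$ lie in its smooth locus, which is the N\'eron model, so $b(Q,Q')=b(Q-Q',O)$. Moreover, $b(Q,O)^2$ is the denominator of the $x$-coordinate of $Q$ on a global minimal Weierstrass equation (see \cite[Theorem IV.6.1 and Corollary IV.9.1]{ATAEC}). By \eqref{eqn:height},
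\begin{equation}\label{eqn:b}
\log b(mP,m'P)\ll(m-m')^2\qquad(m\ne m').
\end{equation}

Fix a finite set of primes $T$, containing those that divide $q\Delta$, outside which all the $\kappa_m$ are units and the divisor of $f$ on $\cE$ has no vertical component. Let $\ell>q$ be a prime and let $\kappa$ be one of the finitely many $\kappa_m$. Let $C/\Q$ be the smooth projective cover of $E$ given by
\[
C\;:\;\kappa z^\ell=f.
\]
It is totally ramified above $Z$ and unramified elsewhere. Its points away from $Z$ are pairs $(Q,z)$. Let $\cC$ be the normalisation of $\cE$ in $\Q(C)$, which is finite over $\cE$, and let $\Cl(\cC)$ be its group of Weil divisor classes.

\begin{lemma}\label{lem:rank}
There is a positive integer $\beta$, independent of $\ell$ and $\kappa$, such that $\rank\Cl(\cC)<\ell^\beta$.
\end{lemma}

\begin{proof}
Let $S=T\cup\{\ell\}$. Outside $S$, the model $\cE$ is smooth, and the closure of $Z$ is \'etale and is the support of $\dv(f/\kappa)$. The multiplicities $1$ and $-q^2$ are prime to $\ell$. So locally on this part of $\cE$ we have $\Q(C)=\Q(E)(t^{1/\ell})$, where $t$ is either a unit or a local equation for the closure of $Z$. Adjoining such a root gives a smooth, and hence normal, scheme. Thus $\cC$ is smooth outside $S$, and the Jacobian $J$ of $C$ has good reduction there.

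The kernel of $\Cl(\cC)\to\Pic(C)$ is generated by the components of the fibres. The fibres outside $S$ are smooth and connected, so they are principal prime divisors. Those above $S$ have $O(\ell)$ components in all, as at most $\ell$ lie over each component of a fibre of $\cE$. Therefore
\[
\rank\Cl(\cC)\le\rank J(\Q)+O(\ell).
\]

By the Riemann--Hurwitz formula, $C$ has genus $1+s(\ell-1)/2$, where $s=\#Z=q^4-1$. Let $A$ be the identity component of the kernel of the norm map $J\to E$. Then $J$ is isogenous to $E\times A$ over $\Q$, so $A$ has dimension $s(\ell-1)/2$ and good reduction outside $S$. A generator $\sigma$ of the covering group acts on $A$ over $\Q(\mu_\ell)$. The sum $1+\sigma+\dots+\sigma^{\ell-1}$ factors through the norm, and so vanishes on $A$. Now apply Lemma~\ref{lem:descent}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Identify $E(\C)$ with a torus $\C/\Lambda$, compatibly with complex conjugation. Each point of $\Omega$ is the centre of a small open disc $U$ that misses $Z$ and meets $E(\R)$ exactly in a diameter. Fix finitely many such discs for which the $\frac12U$ cover $\Omega$.

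Let $N=\ell^\beta$. We claim that, for large $\ell$, there are no $\kappa$, $U$, $X$ and distinct $\ell$-admissible integers $m_1,\dots,m_N$ such that
\begin{equation}\label{eqn:cluster}
\kappa_{m_i}=\kappa,\qquad m_iP\in\tfrac12U,\qquad X\le m_i\le X+\frac{X}{\ell N}\qquad(1\le i\le N).
\end{equation}
Any interval $[Y,2Y]$ is covered by $\ell N$ intervals of this shape. So the claim bounds the number of $\ell$-admissible integers in it by $O(\ell N^2)$, and the proposition follows with $\alpha=2\beta+2$.

Suppose then that \eqref{eqn:cluster} holds. As the $m_i$ are distinct integers, $X\ge\ell N$. Put
\[
Q_i=m_iP,\qquad z_i=\bigl(D_{qm_i}/D_{m_i}^{q^2}\bigr)^{1/\ell}\in\Q,\qquad R_i=(Q_i,z_i).
\]
By Lemma~\ref{lem:f}(i), the $R_i$ are rational points of $C$. By Lemma~\ref{lem:rank} there are $\phi\in\Q(C)^\times$ and integers $c_i$, not all zero, such that
\[
\dv(\phi)=c_1\overline{R_1}+\dots+c_N\overline{R_N}\qquad\text{on $\cC$.}
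\]
The $c_i$ sum to zero. After renumbering, and inverting $\phi$ if necessary, we may assume that $c_1=c:=\max|c_i|$ and that $c_2<0$. Let $\zeta$ be a primitive $\ell$-th root of unity, and put
\[
R_i'=(Q_i,\zeta z_i),\qquad \xi=\frac{\phi(R_1')}{\phi(R_2')}\in\Q(\zeta)^\times.
\]
We shall show that $\xi$ has a large numerator, a small denominator and small conjugates, which is impossible. Let $w$ be the largest divisor of $D_{qm_1}^{1/\ell}$ with no prime factor in $T$, and let $b=\prod_{i<j}b(Q_i,Q_j)$. Lemma~\ref{lem:f}(ii) and Proposition~\ref{prop:val}(iii) give $\ell\log w\ge\gamma X^2-O(\log X)$. Together with \eqref{eqn:b} and \eqref{eqn:cluster}, this shows that for large $\ell$
\begin{equation}\label{eqn:sizes}
\log w\gg\frac{X^2}{\ell},\qquad \log b\ll N^2\Bigl(\frac{X}{\ell N}\Bigr)^2=\frac{X^2}{\ell^2},\qquad N\le\frac{X^2}{\ell^2}.
\end{equation}

\medskip
\noindent\emph{Step 1: $b^{2c}\xi/w^c$ is an algebraic integer.}
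Fix a prime $p$. Let $\OO$ be the local ring of $\cE$ at the reduction of $Q_1$ modulo $p$, and let $\widetilde\OO$ be its integral closure in $\Q(C)$. By normality, a function with effective divisor on $\Spec\widetilde\OO$ lies in $\widetilde\OO$. Its value at $R_1'$ is then $p$-integral, that is, integral over $\Z_{(p)}$, as one sees by evaluating a monic equation over $\OO$ at $Q_1$.

For $j\ne1$ let $t_j\in\OO$ be a local equation for $\overline{Q_j}$, so that $v_p(t_j(Q_1))=v_p(b(Q_1,Q_j))$. On $\Spec\widetilde\OO$ we have $\dv(t_j)\ge\overline{R_j}$, and therefore the function
\[
\Phi=\phi\prod_{j\ne1}t_j^{\,c}\qquad\text{satisfies}\qquad\dv(\Phi)\ge c\,\overline{R_1}.
\]
It follows that $b^c\phi(R_1')$ is $p$-integral. The same argument, applied to $1/\phi$ at $Q_2$, shows that $b^c/\phi(R_2')$ is $p$-integral. This suffices if $p\nmid w$.

Suppose $p\mid w$. Then $p\nmid B_{qm_1}$ by Proposition~\ref{prop:val}(i), so $v_p(z_1)=v_p(w)$ and $v_p(f(Q_1))>0$. As $p\notin T$, the points of $E[q^2]$ remain distinct modulo $p$. Hence $f\in\OO$, and its restriction to the fibre has a simple zero at the reduction of $Q_1$. Thus $f-f(Q_1)$ is a local equation for $\overline{Q_1}$. Now $z\in\widetilde\OO$, and $z-z_1$ divides
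\[
\kappa(z^\ell-z_1^\ell)=f-f(Q_1).
\]
So the divisor of $z-z_1$ on $\Spec\widetilde\OO$ lies above $\overline{Q_1}$. It is therefore horizontal, and the generic fibre shows that it equals $\overline{R_1}$. Hence $\Phi/(z-z_1)^c\in\widetilde\OO$. Since $z-z_1$ takes the value $(\zeta-1)z_1$ at $R_1'$, we conclude that $b^c\phi(R_1')/w^c$ is $p$-integral, as required.

\medskip
\noindent\emph{Step 2: $\log|\xi|\le144\pi Nc$ under every embedding $\Q(\zeta)\subset\C$.}
The function $f/\kappa$ has no zero or pole on $U$, and $\ell$ is odd. So it has a holomorphic $\ell$-th root $\rho$ on $U$ that is real on the diameter $U\cap E(\R)$. In particular $\rho(Q_i)=z_i$. The map
\[
\iota:U\longrightarrow C(\C),\qquad Q\longmapsto(Q,\zeta\rho(Q)),
\]
is holomorphic and injective, and it sends $Q_i$ to $R_i'$. Its image contains no real point, because $\zeta\notin\R$. The zeros and poles of $\phi$ are all real, so $\phi\circ\iota$ is holomorphic and nowhere zero. It takes no value at more than $\deg\phi\le Nc$ points, and Lemma~\ref{lem:Bloch} gives the bound.

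\medskip
A non-zero algebraic integer has a conjugate of absolute value at least $1$. The two steps therefore give
\[
\log w\le2\log b+144\pi N.
\]
By \eqref{eqn:sizes} this implies $X^2/\ell\ll X^2/\ell^2$, which is false for large $\ell$. This proves the claim, and with it the proposition.
\end{proof}

\section{Final Remarks}

\subsection*{Effectivity}
The constant $\ell_0$ of Theorem~\ref{thm:main} is computable from the equation of $E$ and the point $P$. The estimates behind it are all effective, the rank of $E(\Q)$ enters only through an upper bound, and the primes $p_i$ can be found by factoring the terms $B_{q^j}$. Faltings' theorem is used only through Theorem~\ref{thm:ERS}, for the exponents $\ell\le\ell_0$, just as that theorem is used in \cite{NS}. For this reason we obtain no effective bound on $n$.

\subsection*{The non-integrality hypothesis}
The prime $q\mid B_1$ is what forces $n$ to have many divisors. If $P$ is integral, Theorem~\ref{thm:main} still applies to $dP$ whenever $B_d>1$, and so only finitely many of the terms $B_{dn}$ are perfect powers. The method gives no information about large prime indices, and it does not settle the question of Everest, Reynolds and Stevens for integral $P$.

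\begin{thebibliography}{99}

\bibitem{Alfaraj}
A.~Alfaraj, On the finiteness of perfect powers in elliptic divisibility sequences, \emph{J. Th\'eor. Nombres Bordeaux} 35 (2023), 247--258.

\bibitem{Bhakta}
S.~Bhakta, Perfect powers in the product of denominators of elliptic curves, arXiv:2606.00466 (2026).

\bibitem{Cartwright}
M.~L. Cartwright, Some inequalities in the theory of functions, \emph{Math. Ann.} 111 (1935), 98--118.

\bibitem{Conway}
J.~B. Conway, \emph{Functions of one complex variable I}, 2nd ed., Graduate Texts in Mathematics 11, Springer, 1978.

\bibitem{ERS}
G.~Everest, J.~Reynolds and S.~Stevens, On the denominators of rational points on elliptic curves, \emph{Bull. Lond. Math. Soc.} 39 (2007), 762--770.

\bibitem{Faddeev}
D.~K. Faddeev, Invariants of divisor classes for the curves $x^k(1-x)=y^l$ in an $l$-adic cyclotomic field, \emph{Trudy Mat. Inst. Steklov.} 64 (1961), 284--293.

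\bibitem{HS}
M.~Hindry and J.~H. Silverman, \emph{Diophantine geometry: an introduction}, Graduate Texts in Mathematics 201, Springer, 2000.

\bibitem{Mumford}
D.~Mumford, A remark on Mordell's conjecture, \emph{Amer. J. Math.} 87 (1965), 1007--1016.

\bibitem{Neukirch}
J.~Neukirch, \emph{Algebraic number theory}, Grundlehren der mathematischen Wissenschaften 322, Springer, 1999.

\bibitem{NS}
M.~Nowroozi and S.~Siksek, Perfect powers in elliptic divisibility sequences, \emph{Bull. Lond. Math. Soc.} 56 (2024), 3331--3345. Theorem numbers refer to arXiv:2312.08997.

\bibitem{Petho}
A.~Peth\H{o}, Perfect powers in second order linear recurrences, \emph{J. Number Theory} 15 (1982), 5--13.

\bibitem{Reynolds}
J.~Reynolds, Perfect powers in elliptic divisibility sequences, \emph{J. Number Theory} 132 (2012), 998--1015. Section numbers refer to arXiv:1101.2949.

\bibitem{ShoreyStewart}
T.~N. Shorey and C.~L. Stewart, On the Diophantine equation $ax^{2t}+bx^ty+cy^2=d$ and pure powers in recurrence sequences, \emph{Math. Scand.} 52 (1983), 24--36.

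\bibitem{ATAEC}
J.~H. Silverman, \emph{Advanced topics in the arithmetic of elliptic curves}, Graduate Texts in Mathematics 151, Springer, 1994.

\bibitem{AEC}
J.~H. Silverman, \emph{The arithmetic of elliptic curves}, 2nd ed., Graduate Texts in Mathematics 106, Springer, 2009.

\bibitem{YYZ}
J.~Yu, X.~Yuan and S.~Zhou, Quantitativity on the number of rational points in the Mordell conjecture, arXiv:2602.01820 (2026).

\end{thebibliography}

\end{document}
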